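# Solvable points on smooth varieties and Birch's theorem in $O(1.98^d)$ variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth, geometrically integral projective variety of degree $d$ over a field algebraic over $\mathbb Q$. We prove that $X$ has a point over a cyclotomic extension once $\dim X\ge C\cdot 1.98^d$, where $C$ is an absolute constant. We deduce this from a Hasse principle, valid over every number field, that lowers the base $2$ in Birch's theorem.

## 1. Introduction

Let $X$ be a smooth, geometrically integral projective variety of degree $d$ over a field $K$ algebraic over $\mathbb Q$. Wooley [W] proved that $X$ has a point over a solvable extension of $K$ if $\dim X\ge 2^{2^d}$.

A better bound is implicit in work on the circle method, because local obstructions can be removed by a solvable extension (see §2). The best previous thresholds for the Hasse principle are as follows.

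* **Over every number field:** $\dim X\ge (d-1)2^d-1$, by Frei and Madritsch [FM], extending Birch [B], Skinner [S], and Browning and Heath-Brown [BHB]. This gives solvable points in the same range.
* **Over $\mathbb Q$, for a nonsingular form in $n$ variables:** $n\ge 2^{d+1}-3$, by Diao and Wurzinger [DW2], improving [BP] and [DW1].

These thresholds have order at least $2^d$. We improve them by an exponential factor.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $K$ be algebraic over $\mathbb Q$, and let $X$ be a smooth, geometrically integral projective variety of degree $d$ over $K$. If $\dim X\ge C\cdot1.98^d$, then $X$ has a point over $K(\zeta)$ for some root of unity $\zeta$.*

**Theorem 2.** *Under the same hypotheses, if $K$ is a number field, then $X$ satisfies the Hasse principle.*

Both follow from the case of hypersurfaces.

**Theorem 3.** *There is an absolute constant $d_0$ such that, over any number field, every nonsingular form of degree $d\ge d_0$ in $n\ge1.98^d$ variables satisfies the Hasse principle.*

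Theorem 3 is new even over $\mathbb Q$. The constants $C$ and $d_0$ are effective but large, and we claim no improvement on [FM] or [DW2] for small $d$. The method is arithmetic and does not treat transcendental ground fields.

**Method.** We describe the proof over $\mathbb Q$, with variables of size $B$. We use the dilated differencing and the second moment argument of [DW2], but stop after $d-g$ differencings, where $g\approx0.0147d$. This leaves about $B^{2g}$ arcs untreated. We show that they lie near fractions with denominator at most about $B^{2g}$.

If the denominator has no large prime factor, about $d/2$ differencings suffice. Otherwise we need a pointwise saving of about $B^{2g}$. The main new step (§7) shows that, for so small a saving, the first $d/2$ differencings can be replaced by one application of Hölder's inequality with exponent about $2^{0.4851d}$.

The use of shifts and power sums in that step is Vinogradov's idea. Lemma 7.4 is inspired by Rydin Myerson's repulsion principle [RM].

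## 2. Deduction of Theorems 1 and 2

Taking $C$ large, we may assume $\dim X>4d^2$. By [W, Lemma 2.3], which rests on a theorem of Bertram, Ein and Lazarsfeld, $X$ is then a complete intersection. In its linear span it is defined by a nonsingular system of forms of degrees $d_1,\dots,d_R\ge2$ with product $d$.

*Proof of Theorem 2.* If $d<d_0$, apply [FM, Theorem 1.4] and enlarge $C$. If $d\ge d_0$ and $R=1$, apply Theorem 3. If $R\ge2$, then $\mathcal D=\sum d_i\le d/2+2$. By [FM, Theorem 1.3], a nonsingular system in more than $(\mathcal D-1)2^{\mathcal D}$ variables satisfies the Hasse principle. This threshold is $O(1.98^d)$. ∎

*Proof of Theorem 1.* We may assume that $K$ is a number field. By the Lang–Weil estimate and Hensel's lemma, $X(K_v)\ne\emptyset$ for all but finitely many places $v$.

For finite $v$, the maximal unramified extension of $K_v$ is $C_1$ and has extensions of every degree. Hence a system of forms over it has a nontrivial zero whenever the number of variables exceeds the sum of the degrees [L1]. So $X$ has a point over $K_v(\zeta_{r_v})$ for some $r_v$.

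Choose $r$ divisible by $4$ and by $r_v$ for each exceptional finite $v$. Then $X$ has points over all completions of $K(\zeta_r)$, and Theorem 2 applies. ∎

## 3. Notation and tools

From now on $K$ is a number field of degree $N$, with ring of integers $\mathcal O$ and different $\mathfrak d$. The form $F\in\mathcal O[x_1,\dots,x_n]$ is as in Theorem 3 and has a nontrivial zero over every completion.

### Parameters

Put
$$g=\lceil0.0147d\rceil,\quad k=\lceil0.038d\rceil,\quad m=\lceil0.14d\rceil,\quad J=\lceil d/2\rceil,\quad l=\lceil0.97d\rceil,$$
$$D=\binom{m+J}{m},\qquad s=2dD,\qquad \kappa=\frac{km}{k+m}.$$
Let $\phi(a,b)=a\log_2(1+b/a)+b\log_2(1+a/b)$. Then
$$\phi(0.14,0.5)=0.48504\ldots,\qquad \phi(0.102,0.97)=0.48607\ldots,\qquad \log_21.98=0.98550\ldots,$$
and $\kappa/d\to0.02988\ldots$. By Stirling's formula, if $d_0$ is large enough, then
$$n\ge d^62^{d-g},\qquad n\ge d^62^{d-J}D,\tag{3.1}$$
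$$4sm<\binom{m-k+l}{l-1},\tag{3.2}$$
$$2g+6<\min(\kappa,\ d-l).\tag{3.3}$$

We let $B\to\infty$ and put
$$\eta=d^{-3},\qquad T=B^{1-2\eta},\qquad Q=B^{2g+5}.$$
Implied constants may depend on $K$, $F$, the fixed weights, and an arbitrarily small $\varepsilon>0$ whose value may change from line to line. *Negligible* means $O(B^{-A})$ for every $A$.

### Lattices

Let $V=K\otimes_{\mathbb Q}\mathbb R$, and let $\tau$ run over the $N$ embeddings $K\to\mathbb C$. For $x\in V^r$ write $|x|_\tau=\max_i|\tau(x_i)|$ and $|x|=\max_\tau|x|_\tau$. Let $\|x\|$ be the distance from $x$ to $(\mathfrak d^{-1})^r$. For an ideal, write $|\mathfrak a|=(\mathrm N\mathfrak a)^{1/N}$.

Put $\psi(z)=\exp(2\pi i\operatorname{Tr}z)$, and give $\mathbb T=V/\mathfrak d^{-1}$ measure $1$. The *conductor* of $\gamma\in K$ is the ideal $\{a\in\mathcal O:a\gamma\in\mathfrak d^{-1}\}$.

For a fractional ideal $\mathfrak a$ and an element $R\in V$ with positive real components, we have [L2, Ch. V, §1]
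$$\#\{z\in\mathfrak a:|z|_\tau\le R_\tau\text{ for all }\tau\}\asymp1+\frac{\prod_\tau R_\tau}{\mathrm N\mathfrak a}.\tag{3.4}$$
The upper bound also holds for translated boxes. In particular, every nonzero ideal $\mathfrak a\subseteq\mathcal O$ contains a nonzero element of size $O(|\mathfrak a|)$, and so has a complete residue system of that size.

We also use the divisor bound: a nonzero element of $\mathcal O$ has $O(B^\varepsilon)$ factorisations into a bounded number of factors of size $B^{O(1)}$.

### Exponential sums

A family of functions on $V^n$ is *tame* if its members are supported in a fixed compact set and each partial derivative is uniformly bounded. Write
$$\Sigma(W,P)=B^{-nN}\sum_{x\in\mathcal O^n}W(x/B)\psi(P(x)).$$
If $P(Bx)$ has bounded coefficients, the factor $\psi(P(x))$ can be absorbed into a tame weight. We write $\partial_h$ for a directional derivative and $\Delta_hP(x)=P(x+h)-P(x)$. The following four tools are standard.

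**Van der Corput's inequality.** Let $A_1,\dots,A_j\subset\mathcal O^n$ be nonempty sets of vectors of size $O(B)$. Let $h_i$ be the difference of two uniform elements of $A_i$, all choices being independent. For tame $W$ there are tame $W_h$ with
$$|\Sigma(W,P)|^{2^j}\ll\mathbb E_h|\Sigma(W_h,\Delta_{h_1}\cdots\Delta_{h_j}P)|.\tag{3.5}$$

**The Weyl–Davenport inequality.** Let $P\in V[x]$ have degree at most $e$, where $e\ge2$. For tame $W$ and $1\le H\le B$,
$$|\Sigma(W,P)|^{2^{e-1}}\ll \frac{B^\varepsilon}{H^{(e-1)nN}}\#\Big\{y\in(\mathcal O^n)^{e-1}:|y|\ll H,\ \|\nabla\partial_{y_1}\cdots\partial_{y_{e-1}}P\|\ll \frac{H^{e-1}}{B^{e}}\Big\}.\tag{3.6}$$
This is [B, Lemmas 2.1–2.4] for the real polynomial $\operatorname{Tr}P$ in $nN$ variables. Lower order terms play no role there. The weight is removed by Fourier inversion, which changes only the linear terms.

**Poisson summation.** Let $\mathfrak a\subseteq\mathcal O$ and $\prod R_\tau\ge\mathrm N\mathfrak a$. Suppose that $f$ is supported in $|x|\ll B$ and that each partial derivative of $x\mapsto f(Rx)$ is $O(1)$. Then $\hat f(\xi)\ll_A B^{nN}(1+|R\xi|)^{-A}$. Together with (3.4), this gives:

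* **(P1)** The sum $\sum_{x\in\mathfrak a^{\oplus n}}f(x)\psi(\xi\cdot x)$ is negligible unless $|R(\xi-b)|\le B^\varepsilon$ for some vector $b$ with entries in $(\mathfrak{ad})^{-1}$.
* **(P2)** If $\prod R_\tau\ge B^c\,\mathrm N\mathfrak a$ for a fixed $c>0$, then the sum of $f$ over a residue class modulo $\mathfrak a$ is $(\mathrm N\mathfrak a)^{-n}\int f$, up to a negligible error. Here $\mathcal O^n$ has covolume $1$.

**The Deligne–Katz bound** [D, Théorème 8.4], [K]. Let $P\in\mathbb F_q[x_1,\dots,x_n]$ have degree at most $e$ and degree $e$ part $G$, where $2\le e<\operatorname{char}\mathbb F_q$. Put $\sigma=\dim\{\nabla G=0\}$. For a nontrivial additive character $\chi$,
$$\mathbb E_x\,\chi(P(x))\ll_{n,e}q^{-(n-\sigma)/2}.\tag{3.7}$$

### A sublevel estimate

For $0\le j\le d-2$, put
$$\Phi_j(u,x)=\nabla_x\partial_{u_1}\cdots\partial_{u_j}F(x).$$
On the diagonal $u_1=\dots=u_j=x$, this is a nonzero constant multiple of $\nabla F(x)$.

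**Lemma 3.1.** *For finite $v$ let $\Omega_v=\mathcal O_v^{(j+1)n}$, with volume $1$. For infinite $v$ let $\Omega_v$ be a fixed ball in $K_v^{(j+1)n}$. With the normalised absolute value $|\cdot|_v$, which is the square of the usual one at a complex place,*
$$\operatorname{vol}\{z\in\Omega_v:|\Phi_j(z)|_v\le\delta\}\ll\delta^{n/d},$$
*uniformly in $v$ and $\delta>0$.*

*Proof.* Since $F$ is nonsingular, blowing up the origin shows that the ideal $(\nabla F)$ has log canonical threshold $n/(d-1)$. The threshold cannot increase on restriction to a smooth subvariety [La, §9.5]. Restricting to the diagonal, we see that $(\Phi_j)$ has threshold at least $n/(d-1)$ at the origin. By homogeneity the same holds everywhere.

Take a log resolution of $(\Phi_j)$ over $K$. Let $a_i$ and $b_i$ be the orders of the ideal and of the Jacobian along its divisors. Then $b_i-a_in/d>-1$ for all $i$. By change of variables, $\int_{\Omega_v}|\Phi_j|_v^{-n/d}$ is bounded by finitely many convergent monomial integrals.

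For all but finitely many $v$ the resolution has good reduction, as in [De]. Let $q$ be the size of the residue field and put $r=(j+1)n$. There are $O(q^{r-t})$ residue discs whose reduction lies on exactly $t$ divisors, and each contributes $O(q^{t-r})$. So the integrals are bounded uniformly in $v$. Markov's inequality finishes the proof. ∎

## 4. The major arcs

Choose a smooth, compactly supported weight $w=\prod_{v\mid\infty}w_v$ on $V^n$. We take each $w_v$ nonnegative, zero near the origin, and positive at some zero of $F$. Put $S(\alpha)=\Sigma(w,\alpha F)$, so that
$$\sum_{x\in\mathcal O^n,\ F(x)=0}w(x/B)=B^{nN}\int_{\mathbb T}S(\alpha)\,d\alpha.\tag{4.1}$$

Given $\alpha=\gamma+\theta$, with $\gamma\in K$ of conductor $\mathfrak q$, write
$$\Theta_\tau=\max(1,B^d|\theta|_\tau),\qquad \Theta=\Big(\prod_\tau\Theta_\tau\Big)^{1/N}.$$
Let $\mathfrak M\subset\mathbb T$ be the set of $\alpha$ having such a representation with $|\mathfrak q|\Theta\le B^{1/2}$.

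**Proposition 4.1.** *The quantity $B^{dN}\int_{\mathfrak M}S(\alpha)\,d\alpha$ tends to a positive limit.*

*Proof.* The representation is unique, with $\gamma$ taken modulo $\mathfrak d^{-1}$. Indeed, two representations give an element $\theta-\theta'\in(\mathfrak{qq'd})^{-1}$ of norm $O((\Theta\Theta'B^{-d})^N)$, which must vanish.

By (P2) with $R_\tau=B/\Theta_\tau$, we have $S(\alpha)=S_\gamma I(B^d\theta)$ up to a negligible error, where
$$S_\gamma=\mathbb E_{x\bmod\mathfrak q}\,\psi(\gamma F(x)),\qquad I(\theta)=\int w(x)\psi(\theta F(x))\,dx.$$

The map $F:V^n\to V$ is a submersion on the support of $w$. The image of $w\,dx$ therefore has a smooth, compactly supported density, which is positive at $0$. Thus $I$ is integrable and $\int I>0$.

If $\mathfrak q=\mathfrak p^a$, then $S_\gamma\ll(\mathrm N\mathfrak p)^{-3a}$. For $a=1$ this follows from (3.7). For $a\ge2$, averaging over shifts divisible by $\mathfrak p^{\lceil a/2\rceil}$ bounds $|S_\gamma|$ by the proportion of $x$ with $\nabla F(x)\equiv0\pmod{\mathfrak p^{\lfloor a/2\rfloor}}$, and Lemma 3.1 applies.

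Hence $\sum_\gamma S_\gamma$ converges absolutely to the usual product of local densities. This product is positive by Hensel's lemma. The proposition follows by dominated convergence. ∎

## 5. Dilated differencing and the exceptional set

The next lemma is a number field variant of [DW2, Proposition 2.1].

**Lemma 5.1.** *Let $1\le j\le d-g$, and let $c_1,\dots,c_j\in\mathcal O\setminus\{0\}$ satisfy $|c_i|\ll T$. Suppose that*
$$c_1\cdots c_j\alpha=\gamma+\theta,\qquad \gamma\in K,\qquad |\theta|\ll B^{j-d-1}.$$
*Suppose that the conductor $\mathfrak r$ of $\gamma$ is either squarefree with $B^\eta\ll|\mathfrak r|\le B^{2\eta}$, or prime with $B^{2\eta}<|\mathfrak r|\le T$. Then $S(\alpha)\ll B^{-(d+1)N}$.*

*Proof.* In the first case let $A$ be a complete residue system modulo $\mathfrak r$ with elements of size $O(B^{2\eta})$. In the second let $A=\{a\in\mathcal O:|a|<B^{2\eta}/2\}$. In both cases $A$ injects into $\mathcal O/\mathfrak r$ and $\#A\gg B^{\eta N}$.

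Apply (3.5) with $A_i=c_iA^n$ and write $h_i=c_iu_i$. Then
$$\Delta_{h_1}\cdots\Delta_{h_j}F=c_1\cdots c_jP_u,$$
where $P_u\in\mathcal O[x]$ has degree $d-j$ part $\partial_{u_1}\cdots\partial_{u_j}F$. The coefficients of $P_u(Bx)$ are $O(B^{d-j+2\eta j})$, so $\psi(\theta P_u)$ can be absorbed into the weight. By (P2), up to a negligible error,
$$|S(\alpha)|^{2^j}\ll\mathbb E_u\big|\mathbb E_{x\bmod\mathfrak r}\,\psi(\gamma P_u(x))\big|.$$

By the Chinese remainder theorem, the right side is a product over the primes $\mathfrak p\mid\mathfrak r$. Consider one factor, and let $M$ be the size of the image of $A$ modulo $\mathfrak p$. Finitely many primes may be absorbed into the constant.

For the other primes, the cone $\Phi_j=0$ modulo $\mathfrak p$ meets the diagonal only at $0$, so it has dimension at most $jn$. The $u$ for which $\{x:\Phi_j(u,x)=0\}$ has dimension $\sigma$ therefore lie in a variety of bounded degree and codimension at least $\sigma$. They have probability $O(M^{-\sigma})$. By (3.7), the factor at $\mathfrak p$ is
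$$\ll\sum_{\sigma=0}^nM^{-\sigma}(\mathrm N\mathfrak p)^{-(n-\sigma)/2}\ll M^{-n/2}.$$
Thus $|S(\alpha)|^{2^j}\ll B^{\varepsilon-\eta nN/2}$, and (3.1) gives the result. ∎

Define the exceptional set
$$\mathcal E=\{\alpha\in\mathbb T:|S(\alpha)|\ge B^{-(d+1/2)N}\}.$$

**Proposition 5.2.** *We have $\operatorname{meas}\mathcal E\ll B^{(2g+4-d)N}$. Moreover, for large $B$ and each $\alpha\in\mathcal E$, there are $q\in\mathcal O\setminus\{0\}$ and $a\in\mathfrak d^{-1}$ with*
$$|q|\le Q,\qquad |q\alpha-a|\le QB^{-d}.\tag{5.1}$$

*Proof.* Put $j=d-g$ and $L=B^{g+2}$. Fix $\gamma_0$ with prime conductor $\mathfrak r$ satisfying $B^\eta\le|\mathfrak r|\le B^{2\eta}$. By rescaling a fixed bump function, choose $\varphi$ on $\mathbb T$ with mean $1$, supported within $B^{-g-1}$ of $\gamma_0$, and with
$$\hat\varphi(b)\ll_A(1+|b|B^{-g-1})^{-A}\qquad(b\in\mathcal O).$$

Let $c_1,\dots,c_j$ be independent and uniform among the nonzero elements of $\mathcal O$ of size at most $T$. For $\alpha\in\mathcal E$ and large $B$, Lemma 5.1 forces $\varphi(c_1\cdots c_j\alpha)=0$ for every choice. Hence
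$$G(\alpha):=\sum_{0<|b|\le L}\hat\varphi(b)\,\mathbb E_c\,\psi(bc_1\cdots c_j\alpha)$$
satisfies $|G(\alpha)|\ge1/2$ on $\mathcal E$.

This trigonometric polynomial has $O((LT^j)^N)$ frequencies. By the divisor bound, its coefficients are $O(B^\varepsilon T^{-jN})$. Parseval's identity gives $\operatorname{meas}\mathcal E\ll B^\varepsilon(L/T^j)^N$. The first assertion follows because $T^j\ge B^{d-g-1}$.

For the second, put $Z=T^{2g+5}$ and $Y=LT^j/Z$. Grouping $2g+5$ of the $c_i$ together, we write
$$G(\alpha)=T^{-jN}\sum_{|y|\le Y}\sum_{|z|\le Z}a_yb_z\psi(\alpha yz),\qquad a_y,b_z\ll B^\varepsilon.$$
Apply Cauchy–Schwarz in $y$, insert a smooth majorant, and use (P1). For $\alpha\in\mathcal E$ this gives
$$T^{2jN}\ll B^\varepsilon Y^{2N}Z^N\,\#\{q\in\mathcal O:|q|\le2Z,\ \|q\alpha\|\le B^\varepsilon/Y\}.$$
The set on the right therefore has $\gg B^{-\varepsilon}(Z/L^2)^N$ elements. Since $Z/L^2\ge B^{1/2}$, it contains some $q\ne0$. This $q$ satisfies (5.1), because $2Z\le Q$ and $LT^j\ge B^{d+1}$. ∎

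Given (5.1), put $\gamma=a/q$ and $\theta=\alpha-\gamma$. The conductor $\mathfrak q$ divides $q$, and $|q|_\tau\Theta_\tau\le Q$ for every $\tau$. So if $\alpha\notin\mathfrak M$, then
$$B^{1/2}<|\mathfrak q|\Theta\le Q.\tag{5.2}$$

## 6. Conductors without a large prime factor

**Proposition 6.1.** *Suppose that $\alpha=\gamma+\theta$ satisfies (5.2), and that $|\mathfrak p|\le T$ for all primes $\mathfrak p\mid\mathfrak q$. Then $S(\alpha)\ll B^{-(d+1)N}$.*

*Proof.* Let $\operatorname{rad}\mathfrak q$ be the product of the primes dividing $\mathfrak q$.

**Case 1: $|\operatorname{rad}\mathfrak q|\ge B^\eta$.** There is a divisor $\mathfrak r_0\mid\mathfrak q$ that is either prime with $|\mathfrak r_0|\ge B^\eta$, or squarefree with $B^\eta\le|\mathfrak r_0|\le B^{2\eta}$.

Write $\mathfrak q\mathfrak r_0^{-1}=\mathfrak c_1\cdots\mathfrak c_i$, with all $|\mathfrak c_a|\le T$ and $i$ minimal. At most one factor has size at most $T^{1/2}$, so $i\le5g$. Choose nonzero $c_a\in\mathfrak c_a$ with $|c_a|\ll|\mathfrak c_a|$. By (3.4), we can also choose a nonzero $c\in\mathcal O$ with
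$$|c|_\tau\ll(\Theta/\Theta_\tau)^{1/(2g+6)}\quad\text{for all }\tau.$$
Then $c$ has bounded norm and $|c|\ll T$.

Take as multipliers $c_1,\dots,c_i$ and $2g+6$ copies of $c$. Their number is $j=i+2g+6\le d-g$. Their product $b$ satisfies
$$|b\theta|\ll\Theta B^{i-d}\le B^{j-d-1}.$$
Also $(b)=\mathfrak q\mathfrak r_0^{-1}\mathfrak e$ with $\mathrm N\mathfrak e\ll1$, so $b\gamma$ has conductor $\mathfrak r_0/(\mathfrak r_0,\mathfrak e)$. Lemma 5.1 applies.

**Case 2: $|\operatorname{rad}\mathfrak q|<B^\eta$.** Let $\mathfrak c$ be the ideal of least norm with $\mathfrak q\mid\mathfrak c^{J+2}$. Put
$$\mathfrak r=\mathfrak q\mathfrak c^{-J-1}\cap\mathcal O,\qquad\rho_\tau=\Theta_\tau^{-1/(J+2)},\qquad\bar\rho=\Theta^{-1/(J+2)},$$
and regard $\rho=(\rho_\tau)$ as an element of $V$. We have $\mathfrak r\mid\mathfrak c$ and $|\mathfrak c|\le|\mathfrak q|^{1/(J+2)}B^\eta$. Thus (5.2) gives
$$B^{1/(2d)}\le|\mathfrak r|/\bar\rho\le|\mathfrak c|/\bar\rho\le B^{1/10}.\tag{6.1}$$

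Apply (3.5) $J$ times, with shift sets consisting of the vectors with entries in $\mathfrak c$ and $|\cdot|_\tau\le\rho_\tau B$. We obtain
$$|S(\alpha)|^{2^J}\ll\mathbb E_u|\Sigma(W_u,\alpha P_u)|,\qquad P_u=\Delta_{u_1}\cdots\Delta_{u_J}F.$$
In the inner sum replace $x$ by $x+y$. Average over $y\in\mathfrak c^{\oplus n}$, using a smooth nonnegative weight in the variable $y/(\rho B)$. Write
$$P_u(x+y)=P_u(x)+y\cdot\nabla P_u(x)+E.$$
Every monomial of $E$ has degree at least $J+2$ in $(u,y)$. Hence $\psi(\gamma E)=1$, and $\theta E$ has bounded coefficients as a polynomial in $y/(\rho B)$. By (P1), the average over $y$ is negligible unless
$$|\alpha\nabla P_u(x)-b|_\tau\le B^\varepsilon/(\rho_\tau B)\quad\text{for all }\tau\tag{6.2}$$
for some $b$ with entries in $(\mathfrak{cd})^{-1}$.

Suppose that (6.2) holds. The vector $\gamma\nabla P_u(x)-b$ has entries in $\mathfrak c^{-2}\mathfrak d^{-1}$. Since $|\theta\nabla P_u(x)|_\tau\ll1/(\rho_\tau^2B)$, its size at $\tau$ is $O(B^\varepsilon/(\rho_\tau^2B))$. Taking norms and using (6.1), we see that it vanishes. Consequently
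$$\nabla P_u(x)\in(\mathfrak q\mathfrak c^{-1})^{\oplus n},\qquad|\nabla P_u(x)|_\tau\ll B^{d-1+\varepsilon}\rho_\tau^{J+1}.$$
The second bound follows from (6.2) when $\Theta_\tau>1$, and is trivial otherwise.

Every monomial of $\nabla P_u(x)-\Phi_J(u,x)$ has degree at least $J+1$ in $u$. Therefore
$$\Phi_J(u,x)\equiv0\pmod{\mathfrak c^J\mathfrak r},\qquad\Big|\Phi_J\Big(\frac u{\rho B},\frac xB\Big)\Big|_\tau\ll B^\varepsilon\rho_\tau.\tag{6.3}$$

Divide the range of $(u,x)$ into cells by fixing $u$ modulo $\mathfrak{cr}$, fixing $x$ modulo $\mathfrak r$, and fixing $(u/(\rho B),x/B)$ to within $\rho_\tau$ at each $\tau$. By (3.4) and (6.1), each cell has at most a constant times its expected share of the probability.

At each $\mathfrak p\mid\mathfrak r$, dividing $u$ by a local generator of $\mathfrak c$ turns the first condition in (6.3) into $\Phi_J\equiv0\pmod{\mathfrak r}$. The second condition persists throughout a cell, with a larger constant. Applying Lemma 3.1 at these primes and at infinity, we find that (6.3) has probability
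$$\ll B^\varepsilon(|\mathfrak r|/\bar\rho)^{-nN/d}\le B^{\varepsilon-nN/(2d^2)}.$$
This bounds $|S(\alpha)|^{2^J}$, and (3.1) gives the result. ∎

## 7. Conductors with a large prime factor

**Proposition 7.1.** *Suppose that (5.1) holds and that the conductor of $a/q$ has a prime factor $\mathfrak p$ with $|\mathfrak p|>T$. Then $S(\alpha)\ll B^{-(\kappa-1)N}$.*

### Equal power sums over a field

**Lemma 7.2.** *Let $A$ be a set of $M$ elements in a field. The number of $(h_1,\dots,h_{2s})\in(A^m)^{2s}$ with*
$$\sum_{a=1}^sh_a^\mu=\sum_{a=s+1}^{2s}h_a^\mu\qquad\text{for all multi-indices }\mu\text{ with }|\mu|\le l$$
*is $O_d(M^{2s(m-\kappa)})$.*

*Proof.* Let $\mathcal L$ be the space of polynomials of degree at most $l$ in $X_1,\dots,X_m$. For a point $h$, let $\mathcal T_h\subset\mathcal L^*$ be the $m$-dimensional space of functionals $P\mapsto\partial_\xi P(h)$.

Given a solution, choose a maximal set $I$ of indices such that the sum $\mathcal T=\sum_{a\in I}\mathcal T_{h_a}$ is direct. There are $O_d(1)$ choices of $I$. We fix one, put $i=\#I$, and count in two ways.

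First fix the $h_a$ with $a\notin I$. The Jacobian of the system in the remaining $mi$ variables has rank $mi$ at the solutions under consideration. These solutions are isolated, so there are $O_d(1)$ of them by Bézout's theorem. The count is therefore
$$\ll M^{2sm-mi}.\tag{7.1}$$

Next fix instead the $h_a$ with $a\in I$. By maximality, the other points lie in
$$Z=\{h\in A^m:\mathcal T_h\cap\mathcal T\ne0\}.$$
We claim that $\#Z\ll M^{m-k}$.

Write $Z=Z_1\cup\dots\cup Z_m$, where for $h\in Z_b$ there is a vector $\xi(h)$, with $b$th coordinate $1$, whose functional lies in $\mathcal T$. Let $\Lambda$ send $P\in\mathcal L$ to the function $h\mapsto\partial_{\xi(h)}P(h)$ on $Z_b$. Its rank is at most $\dim\mathcal T\le2sm$. If $\deg P\le l-1$, then
$$P=\Lambda(X_bP)-X_b\Lambda(P)\quad\text{on }Z_b.$$
So the polynomials of degree at most $l-1$ span a space of functions on $Z_b$ of dimension at most $4sm$.

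We now use the usual footprint argument. The standard monomials of the vanishing ideal of $Z_b$, for any monomial order, form a basis for the functions on $Z_b$. They are closed under division, and all their exponents are less than $M$.

Suppose that one of them had $m-k+1$ exponents at least $l-1$. Its divisors would include $\binom{m-k+l}{l-1}$ standard monomials of degree at most $l-1$, contrary to (3.2). Thus each standard monomial has at least $k$ exponents below $l-1$. There are $O_d(M^{m-k})$ such monomials, which proves the claim.

The count is therefore also
$$\ll M^{2sm-k(2s-i)}.\tag{7.2}$$
Since $\max(mi,k(2s-i))\ge2s\kappa$, the lemma follows from (7.1) and (7.2). ∎

### Derivatives of high order

Given $z_1,\dots,z_m\in\mathcal O^n$, define forms $F_\mu\in\mathcal O[x]$ of degree $d-|\mu|$ by
$$F(x+h\cdot z)=\sum_\mu h^\mu F_\mu(x),\qquad h\cdot z=h^{(1)}z_1+\dots+h^{(m)}z_m.$$
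For each *level* $i$ with $J<i\le l$, put
$$e=d-i\ge2,\qquad t=\binom{m+i-1}{i}.$$
The ratio $\binom{m+i}{m}/\binom{m+i-1}{m}$ is at most $2$ at these levels. Hence (3.1) gives
$$2^et\le2^{d-J}D\le n/d^6.\tag{7.3}$$
Put $r=\lfloor n/(2d)\rfloor$. For $\beta=(\beta_\mu)_{|\mu|=i}$, write
$$\Psi(\beta,y)=\nabla\partial_{y_1}\cdots\partial_{y_{e-1}}\sum_{|\mu|=i}\beta_\mu F_\mu.$$

**Lemma 7.3.** *The vectors $z_1,\dots,z_m$ can be chosen so that, at each level, there are $r$-dimensional subspaces $Y_1,\dots,Y_{e-1}\subset K^n$ with*
$$|\Psi(\beta,y)|_\tau\asymp|\beta|_\tau\prod_{a=1}^{e-1}|y_a|_\tau$$
*for all $\tau$, all $\beta\in V^t$ and all $y_a\in Y_a\otimes_{\mathbb Q}\mathbb R$.*

*Proof.* Work over $\overline K$. For fixed $\beta\ne0$, choose $c\in\overline K^m$ with $\sum\beta_\mu c^\mu/\mu!\ne0$. The substitution $z_b=c_bx$, $y_a=x$ turns $\Psi$ into a nonzero multiple of $\nabla F(x)$. So the cone $\Psi=0$ in the variables $(z,y)$ meets an $n$-dimensional linear space only at $0$. It therefore has codimension at least $n$.

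Now let $[\beta]$ vary in $\mathbb P^{t-1}$. For general $z$, the set of $y$ with $\Psi(\beta,y)=0$ for some $\beta\ne0$ has codimension at least $n-t+1>n/2$. This set is invariant under scaling each $y_a$.

A product $\prod\mathbb P(Y_a)$ has dimension less than $n/2$. Since $\mathrm{GL}_n^{e-1}$ acts transitively on $(\mathbb P^{n-1})^{e-1}$, a general such product misses the image of that set. These general choices can be made over $K$, with $z$ integral, for all levels simultaneously. The estimate follows by compactness and multilinearity. ∎

Fix these choices, which do not depend on $B$. At level $i$, put
$$\nu=2^{e+1}sd/r,\qquad H=B^\nu.$$
By (7.3), we have $0<\nu<1$ and
$$3dt\nu\le\frac{s}{2d}.\tag{7.4}$$

**Lemma 7.4.** *At each level $i$ there is a symmetric set $\mathcal R_i\subset V^t$, covered by $O(H^{e(t+1)N})$ balls of radius $B^{-e}$, with the following property. Suppose that $P\in V[x]$ has degree at most $e$ and degree $e$ part $\sum\beta_\mu F_\mu$, where $|\beta|\le H^{-e}$ and $\beta\notin\mathcal R_i$. Then, for tame $W$ and large $B$,*
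$$|\Sigma(W,P)|\le B^{-2sdN}.$$

*Proof.* Let $\mathcal R_i$ consist of the $\beta$ such that $|b\beta|\le H^eB^{-e}$ for some $b\in\mathcal O$ with $0<|b|\le H^e$. There are $O(H^{eN})$ choices of $b$. For each, the number of balls required is
$$\ll\prod_\tau(H^e/|b|_\tau)^t\le H^{etN}.$$

Suppose that $|\Sigma(W,P)|>B^{-2sdN}$. By (3.6), a proportion $\gg B^{-\varepsilon}H^{-rN/2}$ of the integral tuples with $|y|\ll H$ satisfy
$$\|\Psi(\beta,y)\|\ll H^{e-1}B^{-e}.\tag{7.5}$$

The same holds, with different constants, among tuples with $y_a\in Y_a\cap\mathcal O^n$. To see this, fix all entries except $y_1$. The admissible $y_1$ lie in $O(H^{(n-r)N})$ cosets of $Y_1\cap\mathcal O^n$. Take the most popular coset and subtract one admissible element from all the others. This loses only a constant factor in density, and preserves (7.5) by linearity. Sum over the other entries, and repeat for $y_2,\dots,y_{e-1}$.

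Tuples with some $y_a=0$ have proportion $O(H^{-rN})$. So (7.5) holds for a tuple with all $y_a\in Y_a\setminus\{0\}$. Since $|\Psi(\beta,y)|\ll H^{-1}$, we have $\|\Psi(\beta,y)\|=|\Psi(\beta,y)|$ for large $B$.

Let $b$ be a product of one nonzero coordinate from each $y_a$. Then $0<|b|\ll H^{e-1}$, and Lemma 7.3 gives $|b\beta|\ll H^{e-1}B^{-e}$. Hence $\beta\in\mathcal R_i$. ∎

### Proof of Proposition 7.1

**Hölder's inequality.** Let $A=\{b\in\mathcal O:|b|<T/2\}$. This set has $\asymp T^N$ elements and injects into $\mathcal O/\mathfrak p$.

In $S(\alpha)$, replace $x$ by $x+h\cdot z$ and average over $h\in A^m$. Write $\|f\|_2^2=B^{-nN}\sum_x|f(x)|^2$. Hölder's inequality gives
$$|S(\alpha)|^{2s}\ll\|\mathbb E_{\mathbf h}f_{\mathbf h}\|_2^2.$$
Here $\mathbf h=(h_1,\dots,h_s)$ is uniform in $(A^m)^s$, and
$$f_{\mathbf h}(x)=W_{\mathbf h}(x/B)\,\psi\Big(\alpha\sum_\mu\lambda_\mu(\mathbf h)F_\mu(x)\Big),\qquad\lambda_\mu(\mathbf h)=\sum_{b=1}^sh_b^\mu,$$
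with tame weights $W_{\mathbf h}$.

For a set $E$ of tuples and a partition $\mathcal P$ of all tuples, put
$$f_E=\mathbb E_{\mathbf h}1_E(\mathbf h)f_{\mathbf h},\qquad\mathcal N(\mathcal P)=\sum_{E\in\mathcal P}\|f_E\|_2^2.$$
Let $\mathcal P_J$ be the partition according to the values of all $\lambda_\mu$ with $|\mu|\le J$. It has $O(B^{JDN})$ parts, and $JD\le s/2$. By Cauchy–Schwarz,
$$|S(\alpha)|^{2s}\ll B^{sN/2}\mathcal N(\mathcal P_J).\tag{7.6}$$

**Refining one level at a time.** For $J<i\le l$, choose two nested dyadic grids on $\mathbb T^t$. The coarse grid has $O(H^{etN})$ cells, each of diameter at most $H^{-e}$. The fine cells have diameter at most $B^{-e}$ and comparable to it.

Refine $\mathcal P_{i-1}$ according to the coarse cell containing $(\alpha\lambda_\mu(\mathbf h))_{|\mu|=i}$, and call the result $\mathcal P_i'$. Refine further by the fine cell to obtain $\mathcal P_i$. Cauchy–Schwarz gives
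$$\mathcal N(\mathcal P_{i-1})\ll H^{etN}\mathcal N(\mathcal P_i').$$

Let $\mathbf h,\mathbf h'$ lie in the same part of $\mathcal P_i'$. Let $\beta_\mu$ be a smallest representative of $\alpha(\lambda_\mu(\mathbf h)-\lambda_\mu(\mathbf h'))$ modulo $\mathfrak d^{-1}$. For $|\mu|<i$ we have $|\beta_\mu|\le B^{|\mu|-d}$. In the inner product of $f_{\mathbf h}$ and $f_{\mathbf h'}$, these terms can therefore be absorbed into the weight. Lemma 7.4 now gives
$$|\langle f_{\mathbf h},f_{\mathbf h'}\rangle|\le B^{-2sdN}\qquad\text{unless }(\beta_\mu)_{|\mu|=i}\in\mathcal R_i.$$

Call two parts of $\mathcal P_i$ *linked* if they lie in the same part of $\mathcal P_i'$ and contain tuples for which this exception occurs. By the covering bound in Lemma 7.4, each part is linked to $O(H^{e(t+1)N})$ parts.

Expand $\mathcal N(\mathcal P_i')$ as a sum of inner products of parts of $\mathcal P_i$. For linked pairs use $2|\langle f_E,f_{E'}\rangle|\le\|f_E\|_2^2+\|f_{E'}\|_2^2$. The unlinked pairs contribute at most $B^{-2sdN}$ in total. Thus
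$$\mathcal N(\mathcal P_{i-1})\ll H^{3dtN}\big(\mathcal N(\mathcal P_i)+B^{-2sdN}\big).$$
By (7.4), the factor here is at most $B^{sN/(2d)}$. Iterating over fewer than $d$ levels and using (7.6), we obtain
$$|S(\alpha)|^{2s}\ll B^{sN}\big(\mathcal N(\mathcal P_l)+B^{-2sdN}\big).\tag{7.7}$$

**The last partition.** Since $\|f_{\mathbf h}\|_2\ll1$, the quantity $\mathcal N(\mathcal P_l)$ is at most a constant times the probability that two independent tuples lie in the same part of $\mathcal P_l$.

For such tuples and $|\mu|\le l$, put $\lambda=\lambda_\mu(\mathbf h)-\lambda_\mu(\mathbf h')$. Then $|\lambda|\ll B^l$, and $|\alpha\lambda-b|\le B^{l-d}$ for some $b\in\mathfrak d^{-1}$. By (5.1) and (3.3),
$$|a\lambda-qb|\le|(a-q\alpha)\lambda|+|q(\alpha\lambda-b)|\ll QB^{l-d}=o(1).$$
As $a\lambda-qb$ lies in the lattice $\mathfrak d^{-1}$, it vanishes for large $B$. So $\lambda$ lies in the conductor of $a/q$, and hence in $\mathfrak p$.

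The two tuples therefore have equal power sums modulo $\mathfrak p$ up to degree $l$. Lemma 7.2 over $\mathcal O/\mathfrak p$ gives $\mathcal N(\mathcal P_l)\ll T^{-2s\kappa N}$. Substituting in (7.7),
$$|S(\alpha)|\ll B^{N/2}T^{-\kappa N}\le B^{-(\kappa-1)N}.\qquad∎$$

## 8. Proof of Theorem 3

Let $B$ be large and let $\alpha\in\mathcal E\setminus\mathfrak M$. Then (5.1) and (5.2) hold. By Proposition 6.1 and the definition of $\mathcal E$, the conductor has a prime factor with $|\mathfrak p|>T$. So Proposition 7.1 applies.

Using the measure bound in Proposition 5.2 and then (3.3),
$$\int_{\mathbb T\setminus\mathfrak M}|S(\alpha)|\,d\alpha\ll B^{-(d+1/2)N}+B^{(2g+5-\kappa-d)N}=o(B^{-dN}).$$
By (4.1) and Proposition 4.1, there is a constant $c>0$ with
$$\sum_{x\in\mathcal O^n,\ F(x)=0}w(x/B)\sim cB^{(n-d)N}.$$
Since $w(0)=0$, the form $F$ has a nontrivial zero over $K$. This proves Theorem 3, and hence Theorems 1 and 2. ∎
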